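# Sharp local rigidity of quasi-affine actions of higher rank groups and lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fisher and Margulis proved that quasi-affine actions of higher rank semisimple groups and their lattices are locally rigid under perturbations that are small in a high $C^k$ norm, with a loss of $\frac12\dim X+3$ derivatives. We show that $C^1$-smallness suffices and that the loss is arbitrarily small. Every $C^1$-small perturbation is topologically conjugate to the original action. A $C^1$-small perturbation of class $C^r$, $1<r\le\infty$, is conjugate to it by a diffeomorphism that is $C^s$ for every $s<r$. The endpoint $s=r<\infty$ fails in general.

## 1. Introduction

Let $J$ be a connected semisimple Lie group all of whose simple factors have real rank at least two. Let $G$ be $J$ or a lattice in $J$. Let $H$ be a connected real algebraic group, $\Lambda<H$ a cocompact lattice, and $M$ a closed Riemannian manifold, possibly a point. Put $X=H/\Lambda\times M$ and $d=\dim X$. A continuous homomorphism $\rho:G\to\mathrm{Diff}^\infty(X)$ is *quasi-affine* if
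$$\rho(g)(y,z)=(gy,\iota(g,y)z),$$
where $G$ acts on $H/\Lambda$ by affine maps and $\iota$ is a cocycle with values in $\mathrm{Isom}(M)$.

Fix a compact symmetric generating neighbourhood $S$ of the identity in $G$. For real $r\ge1$, a *$C^r$ action* is a continuous homomorphism $\rho':G\to \mathrm{Diff}^1(X)$ such that $\rho'(S)$ is bounded in $C^r$. Non-integer exponents refer to Hölder classes. A $C^\infty$ action is one that is $C^r$ for all $r$. Embed $X$ in a Euclidean space and put
$$d_r=d_r(\rho')=\sup_{g\in S}\|\rho'(g)-\rho(g)\|_{C^r}.$$
We call $\rho$ *$C^{r,s}$ locally rigid* if every $C^r$ action with $d_r$ small is conjugate to $\rho$ by a homeomorphism that tends to the identity in $C^s$ as $d_r\to0$.

### Previous results

To my knowledge, the best result for general quasi-affine actions is still that of Fisher and Margulis [FM3]. They prove $C^{3,0}$ and $C^{\infty,\infty}$ local rigidity, and $C^{k,k-d/2-3}$ local rigidity for $k$ above a threshold $k_0(\rho)$. Their smooth conjugacy requires closeness in $C^k$ with $k>k_0$.

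More is known for special classes.

- Isometric actions of discrete Kazhdan groups are $C^{k,k-\kappa}$ locally rigid for $k>1$ and $\kappa>0$ [FM2]. This requires $C^k$-closeness.
- For Anosov and weakly hyperbolic actions, which have no central direction, $C^1$-small perturbations were treated by Katok and Spatzier [KS] and by Margulis and Qian [MQ]. See also [GHS], [BRW] and [L].
- Certain products of Anosov and trivial actions were treated by Niţică and Török [NT].

In a related direction, Lee and Miller [LM] recently promoted measurable invariant metrics to regular ones for $C^r$ actions of Kazhdan groups, when $r\ge 10\lfloor d/4\rfloor+9$.

### New results

**Theorem A.** *Let $\rho$ be a quasi-affine action of $G$.*

1. *For every $C^1$ action $\rho'$ with $d_1$ small enough there is a homeomorphism $h=h_{\rho'}$ with $h\circ\rho(g)=\rho'(g)\circ h$ for all $g\in G$. For each $p<\infty$ there are $\varepsilon_p,C_p>0$ such that $\|h-\mathrm{id}\|_{W^{1,p}}\le C_p\,d_1$ whenever $d_1<\varepsilon_p$.*
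2. *For $1\le s<r<\infty$ there is $\varepsilon(r,s)>0$ with the following property. If $\rho'$ is $C^r$ and $d_1<\varepsilon(r,s)$, then $h_{\rho'}$ is a $C^s$ diffeomorphism. Its $C^s$ norm is bounded in terms of $\rho,r,s$ and an upper bound for $d_r$.*
3. *For each $\alpha>0$ there is $\varepsilon(\alpha)>0$ with the following property. If $1+\alpha\le r\le\infty$, $\rho'$ is $C^r$ and $d_1<\varepsilon(\alpha)$, then $\rho'$ is conjugate to $\rho$ by a diffeomorphism that is $C^s$ for every $s<r$. It can be chosen arbitrarily $C^1$-close to $h_{\rho'}$.*

Sobolev embedding and interpolation give the following.

**Corollary.** *Every quasi-affine action is $C^{r,s}$ locally rigid for all real $r\ge1$ and $0\le s<r$. Every smooth action that is sufficiently $C^1$-close to it is smoothly conjugate to it.*

Thus $C^{3,0}$ improves to $C^{1,1-\kappa}$ and the threshold $k_0$ disappears. The loss $d/2+3$ becomes arbitrarily small, and no derivative of order greater than one has to be small for the conjugacy to exist. The remaining loss cannot be removed in general.

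**Theorem B.**

1. *An isometric action of a finitely generated group on a closed manifold that has an infinite orbit is not $C^{r,r}$ locally rigid for any $r\in[1,\infty)$. Indeed, there are arbitrarily $C^r$-close actions that are not $C^r$ conjugate to it.*
2. *If the central foliation of $\rho$, defined in §2, has dimension zero, then $\rho$ is $C^{r,r}$ locally rigid for every non-integer $r>1$.*

Part 1 applies to affine actions. An example is the group of $\mathbb Z[\sqrt2]$-points of $\mathrm{SO}(x_1^2+x_2^2+x_3^2-\sqrt2x_4^2-\sqrt2x_5^2)^0$, acting on $\mathrm{SO}(5)$ by translations through Galois conjugation. Part 2 applies to $\mathrm{SL}_n(\mathbb Z)$ acting on $\mathbb T^n$ for $n\ge3$.

### Method

We use two deep results: the transverse semiconjugacy of [FM1], and strong property (T), due to Lafforgue, de Laat and de la Salle [dlS]. The main new ingredient is a scale-by-scale linear estimate (§3). It comes from an overdetermined elliptic system built from the stable directions of finitely many group elements. It gives both the existence of the conjugacy (§5) and its regularity (§6).

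Several ideas are borrowed. The linear estimate is in the spirit of radial source estimates [BL]. That Zariski density can force regularity of a conjugacy was shown in [GHS]. Averaging metrics by strong (T) comes from [BFH]. Section 4 is a Hölder version of the leaf conjugacy of [HPS] and [FM3]. The ultralimit in §5 and the iteration in §8 follow [FM2]. Section 7 uses an argument of Ball [B].

## 2. Preliminaries

By pulling back actions we may assume that $J$ is simply connected. Let $|g|$ be the least $n\ge1$ with $g\in S^n$. We write $gx=\rho(g)x$ for points, $gw=D\rho(g)w$ for vectors, and $(gu)(x)=g(u(g^{-1}x))$ for sections. The action $\rho$ preserves the product volume, which we normalize to have mass one.

Constants $C,c>0$ do not depend on $\rho'$. The symbol $o(1)$ denotes a quantity that tends to $0$ with $d_1$, uniformly on $X$ and for $g$ in any fixed compact set. Assertions about $\rho'$ are made for $d_1$ small enough.

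We quote three results.

**(I) Structure** ([FM1, §6], [FM3, §2.1]). There is a normal subgroup $G'$ of finite index in $G$, equal to $G$ if $G=J$, with the following property. In the trivialization of $T(H/\Lambda)$ by right-invariant vector fields, $G'$ acts through a representation $\sigma=\sigma^E\sigma^K$ on $\mathfrak h$. Here $\sigma^E$ is a representation of $J$, $\sigma^K$ is a bounded representation of $G'$, and the two commute.

Write $\mathfrak h=\mathfrak z\oplus\mathfrak m$, where $\mathfrak z$ is the fixed space of $\sigma^E$ and $\mathfrak m$ is the sum of its nontrivial irreducible subrepresentations. Then $\mathfrak z$ is the Lie algebra of a closed subgroup $Z$. The *central foliation* $\mathcal F$, tangent to $\mathfrak z\oplus TM$, is smooth and $G$-invariant.

We write $x\sim y$ if $x,y$ are nearby points of one plaque of $\mathcal F$. We put $Q=TX/T\mathcal F=X\times\mathfrak m$. If $Q$ or $T\mathcal F$ is zero, the corresponding steps below are vacuous.

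**(II) Transverse semiconjugacy** ([FM1, Theorem 1.8], [FM3, §2.2]). There is a continuous map $\theta:X\to X$, at uniform distance $o(1)$ from the identity, such that
$$\theta(\rho'(g)x)\sim g\,\theta(x)\tag{2.1}$$
for all $x$ and all $g$ in any fixed compact subset of $G'$.

The cited theorem gives a continuous $G'$- and $\Lambda$-equivariant map $f:(H\times M,\rho')\to Z\backslash H$ that tends to the natural projection as $d_1\to0$. To obtain $\theta$, send $x$ to the nearest point in the fibre of that projection over $f(x)$.

**(III) Strong property (T)** ([dlS, Theorems 1.3 and 1.5, and §5]). Let $1<p<\infty$. There are $c,C>0$ and probability measures $\nu_n$ on $S^n$ with the following property. Let $\pi$ be a strongly continuous representation of $G$ on a closed subspace of an $L^p$ space, with $\|\pi(g)\|\le Le^{c|g|}$. Then there is a projection $P$ onto the invariant vectors with
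$$\|\pi(\nu_n)-P\|\le CL^2e^{-cn}.$$

We also use an elementary fact, proved by expanding a product of generators: a block triangular cocycle whose diagonal blocks grow polynomially in $|g|$ itself grows polynomially.

The bundle $T\mathcal F$ is an extension of $X\times\mathfrak z$ by $TM$, and $G$ is uniformly bounded on both. So $G$ grows polynomially on every tensor bundle of $T\mathcal F$, and its leafwise Jacobians are uniformly bounded above and below.

For $a\in G'$, let $\mathfrak m^s_a$ and $\mathfrak m^{cs}_a$ be the sums of the generalized eigenspaces of $\sigma(a)|_{\mathfrak m}$ for eigenvalues of modulus $<1$ and $\le1$. They are the same for $\sigma^E(a)$.

**Lemma 2.1.** *There is a finite set $A\subset G'$ such that, for all nonzero $\xi\in\mathfrak m^*$ and $w\in\mathfrak m$, some $a\in A$ satisfies both $\xi|_{\mathfrak m^s_a}\ne0$ and $w\notin\mathfrak m_a^{cs}$.*

*Proof.* By Borel density and [Pr], $G'$ contains an element $a_0$ that is $\mathbb R$-regular in the adjoint group. Its hyperbolic part is nontrivial in every simple factor. On each irreducible summand of $\mathfrak m$ this hyperbolic part is therefore nontrivial and of determinant one, so it has eigenvalues on both sides of $1$.

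Hence the $J$-translates of $\mathfrak m^s_{a_0}$ span $\mathfrak m$, and those of $\mathfrak m^{cs}_{a_0}$ intersect in $0$. The conditions $\xi|_{g\mathfrak m^s_{a_0}}\neq0$ and $w\notin g\mathfrak m^{cs}_{a_0}$ thus define nonempty Zariski open subsets of the irreducible set $\sigma^E(J)$. By Borel density some $g\in G'$ satisfies both, and we take $a=ga_0g^{-1}$. The conditions are open in $(\xi,w)$, so compactness of the unit spheres gives a finite set. ∎

For $a\in A$, let $E^{cs}_a\subset TX$ be the preimage of $\mathfrak m_a^{cs}$. Positive powers of $a$ grow polynomially on $E_a^{cs}$ and expand $TX/E^{cs}_a$ exponentially. The graph transform therefore gives a continuous invariant splitting
$$TX=E^{cs}_a\oplus E^u_a,\qquad\text{and}\qquad \bigcap_{a\in A}E^{cs}_a=T\mathcal F.\tag{2.2}$$

## 3. The linear estimate

Fix an integer $m\ge1$ and $2\le p<\infty$. For sections of a vector bundle, $\|\cdot\|_k$ denotes the $W^{k,p}$ norm. The norm $\|\cdot\|_{\mathcal F}$ is the Sobolev norm that uses only derivatives along $\mathcal F$, of order at most $m$. For $u\in L^p$ and $0<t\le1$ put
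$$\omega(u,t)=\inf_w\big(\|u-w\|_0+t^m\|w\|_m\big),\qquad \omega_{\mathcal F}(u,t)=\inf_w\big(\|u-w\|_0+t^m\|w\|_{\mathcal F}\big),$$
$$\Omega(u,t)=\sup_{g\in S}\omega(gu-u,t).$$
These quantities are nondecreasing in $t$, and $\omega_{\mathcal F}\le C\omega$. Telescoping gives $\omega(gu-u,t)\le C_n\Omega(u,t)$ for $g\in S^n$.

We use three standard facts.

**(a)** In a finite atlas, $\omega(u,t)$ is comparable to $t^m\|u\|_0+\sup_{|y|\le ct}\|\Delta_y^mu\|_0$, where $\Delta_y^m$ is the $m$-th difference [JS]. So for $0<s<m$, the quantity $\sup_tt^{-s}\omega(u,t)$ is a norm on the Besov space $B^s_{p,\infty}$. This space contains $C^s$ and embeds compactly in $C^{s'}$ for $0\le s'<s-d/p$. For $s=m$ the supremum is comparable to $\|u\|_m$.

**(b)** Let $u_t$ be obtained from $u$ by a partition of unity and convolution at scale $t$ in foliation charts, using a kernel with vanishing moments of orders $1,\dots,m-1$. Then
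$$\|u-u_t\|_0+t^m\|u_t\|_m\le C\omega(u,t),\qquad t^m\|u_t\|_{\mathcal F}\le C\omega_{\mathcal F}(u,t).$$

**(c)** Let $\nabla_{\mathcal F}$ be a leafwise covariant derivative. For every $\epsilon>0$,
$$\|w\|_{m-1}+\|\nabla_{\mathcal F}w\|_{m-1}\le\epsilon\|w\|_m+C_\epsilon\|w\|_{\mathcal F}.$$
This follows by rescaling the transverse variables in the Euclidean inequality $\|w\|_m\le C(\|w\|_0+\sum_i\|\partial_i^mw\|_0)$.

**Proposition 3.1.** *Let $E$ be $Q$ or a tensor bundle of $T\mathcal F$. For every $\gamma>0$ there is $C$ such that, for all $u\in L^p(E)$ and $t,\tau\in(0,1]$,*
$$\omega(u,t)\le C\tau^{-\gamma}\big[\omega(u,\tau t)+\Omega(u,t)+\omega_{\mathcal F}(u,t)\big].$$

*Proof.* List as $(a_i,V_i,\ell_i)$, $i\geq1$, the finitely many triples of the following kind.

- The element $a$ belongs to $A$.
- The vector field $V$ is the right-invariant field given by a member of a fixed basis of $\mathfrak m^s_a$, with zero component along $M$.
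- If $E=Q$, then $\ell$ belongs to a fixed basis of the annihilator of $\mathfrak m^{cs}_a$. Otherwise $\ell$ belongs to a fixed finite set of smooth sections that span $E^*$ at every point.

In both cases $|a_i^n\ell_i|\le Cn^C$ for $n\ge1$. Moreover, there is $\lambda<1$ such that $a_i^nV_i$ is the sum of a right-invariant field of size at most $C\lambda^n$ and a smooth field tangent to $\mathcal F$.

Put $D_0=\nabla^m_{\mathcal F}$ and $D_iw=V_i^m(\ell_iw)$. The joint symbol of these operators is injective at every covector $\xi\ne0$. If $\xi|_{T\mathcal F}\neq0$, this is due to $D_0$. Otherwise $\xi\in\mathfrak m^*$, and Lemma 2.1 gives, for each $w\neq0$, an index $i$ with $\xi(V_i)^m\ell_i(w)\ne0$.

So $\mathcal L=1+\sum_{i\ge0}D_i^*D_i$ is elliptic and positive. Its inverse is a pseudodifferential operator of order $-2m$. Set
$$\Pi_0=\mathcal L^{-1}(1+D_0^*D_0),\qquad \Pi_i=\mathcal L^{-1}D_i^*D_i\quad(i\geq1).$$
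These operators have order zero and sum to the identity. By the $L^p$ theory of pseudodifferential operators [T], they are bounded on $L^p$ and on $W^{m,p}$, and
$$\|\Pi_0w\|_m\le C\|w\|_{\mathcal F},\qquad\|\Pi_iw\|_0\le C\|\ell_iw\|_0,\qquad\|\Pi_iw\|_m\le C\|D_iw\|_0.$$
For every $n$ we have
$$u=\Pi_0u+\sum_{i\ge1}\Pi_i(u-a_i^{-n}u)+\mathcal K_nu,\qquad\mathcal K_n=\sum_{i\ge1}\Pi_ia_i^{-n}.\tag{3.1}$$
The first two terms contribute at most $C\omega_{\mathcal F}(u,t)+C_n\Omega(u,t)$ to $\omega(u,t)$.

For the third term, note that
$$\ell(a^{-n}w)=\big((a^n\ell)w\big)\circ a^n,\qquad V^m\big(\ell(a^{-n}w)\big)=\big((a^nV)^m((a^n\ell)w)\big)\circ a^n.\tag{3.2}$$
Since volume is preserved, $\|\mathcal K_nw\|_0\le Cn^C\|w\|_0$. Now expand the second expression. The term in which all $m$ derivatives fall on $w$ and come from the right-invariant part of $a^nV$ has norm at most $Cn^C\lambda^{mn}\|w\|_m$. Every other term has order less than $m$ or contains a leafwise derivative. By (c),
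$$\|\mathcal K_nw\|_m\le Cn^C\lambda^{mn}\|w\|_m+C_n\|w\|_{\mathcal F}.$$

Apply these two bounds to $u-u_{\lambda^nt}$ and $u_{\lambda^nt}$ respectively, and use (b). We obtain
$$\omega(u,t)\le Cn^C\omega(u,\lambda^nt)+C_n\big[\Omega(u,t)+\omega_{\mathcal F}(u,t)\big].$$
Fix $n$ with $Cn^C\le\lambda^{-n\gamma}$. Iterating this inequality $k$ times, where $k$ is least with $\lambda^{nk}\le\tau$, proves the proposition. ∎

**Lemma 3.2.** *Let $0<s_0\le s$ and $0<\tau<1$. Suppose that $f(t)=O(t^{s_0})$ and that $f(t)\le\frac12\tau^{-s_0}f(\tau t)+Kt^s$ on $(0,1]$. Then $f(t)\le2Kt^s$.*

*Proof.* Iteration gives $f(t)\le2^{-k}\tau^{-ks_0}f(\tau^kt)+2Kt^s$. Let $k\to\infty$. ∎

Let $E$ be a tensor bundle of $T\mathcal F$. Its bundle of leafwise $m$-jets has an invariant filtration with quotients $\mathrm{Sym}^jT^*\mathcal F\otimes E$. So $G$ grows polynomially for both $\|\cdot\|_0$ and $\|\cdot\|_{\mathcal F}$. By (III), the averaging operators $\nu_n$ converge exponentially to a projection $P$ in both operator norms.

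**Lemma 3.3.** *For $0<s\le m$ we have $\sup_tt^{-s}\omega(Pu,t)\le C\sup_tt^{-s}\omega(u,t)$.*

*Proof.* Suppose $\omega(u,t)\le t^s$. Then $\omega_{\mathcal F}(Pu,t)\le Ct^s$ and $\Omega(Pu,t)=0$. Also, for every $n$,
$$\omega(Pu,t)\le\|Pu-\nu_nu\|_0+\omega(\nu_nu,t)\le Ce^{-cn}+e^{Cn}t^s.$$
Thus $\omega(Pu,t)=O(t^{s_0})$ for some $s_0\in(0,s]$ independent of $u$. Apply Proposition 3.1 with $\gamma=s_0/2$ and $\tau$ small, and then Lemma 3.2. ∎

When $\iota$ is not constant, a product metric need not be invariant along $\mathcal F$. Lemma 3.3 supplies a metric that is.

**Corollary 3.4.** *The action $\rho$ preserves a smooth metric on $T\mathcal F$.*

*Proof.* Let $q$ be any smooth metric on $T\mathcal F$. By Lemma 3.3 with $p=2$ and $s=m$ arbitrary, the invariant form $Pq$ is smooth. The forms $gq$ are positive, and their determinants relative to $q$ are at least some $c>0$. This is a closed convex condition, so $Pq$ satisfies it too. ∎

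Extend this metric to $TX$ and let $N=(T\mathcal F)^\perp$. Write $u=u^c+u^N$ for the corresponding decomposition. From now on $\nabla_{\mathcal F}$ is the leafwise Levi-Civita connection.

On tensor bundles of $T\mathcal F$ the action is now isometric. Hence $P$ is a contraction of $L^p$, and for every $p$ it is the restriction of the orthogonal projection in $L^2$. It commutes with $\nabla_{\mathcal F}$ and with multiplication by bounded invariant functions.

If $Pv=0$, then $v=(v-\nu_nv)+(\nu_n-P)v$. Choosing $n$ with $\|\nu_n-P\|\le\frac12$ in both operator norms gives
$$\|v\|_0\le C\sup_{g\in S}\|gv-v\|_0,\qquad\omega_{\mathcal F}(v,t)\le C\Omega(v,t)\qquad\text{if }Pv=0.\tag{3.3}$$

**Proposition 3.5.** *For every $\gamma>0$ there is $C_\gamma$ such that every $u\in L^p(TX)$ with $Pu^c=0$ satisfies*
$$\omega(u,t)\le C_\gamma\tau^{-\gamma}\big[\omega(u,\tau t)+\Omega(u,t)\big]\qquad(0<t,\tau\le1).$$

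*Proof.* Let $\bar u$ be the image of $u$ in $Q$. The functionals $\ell_i$ used for $E=Q$ span $\mathfrak m^*$, and $a_i^n\ell_i\to0$ as $n\to\infty$. On scalar functions $\omega_{\mathcal F}$ is $G$-invariant. So the first identity in (3.2) gives, for a large fixed $n$,
$$\omega_{\mathcal F}(\bar u,t)\le C\sum_i\omega_{\mathcal F}\big(\ell_i(a_i^{-n}\bar u),t\big)+C_n\Omega(\bar u,t)\le\tfrac12\omega_{\mathcal F}(\bar u,t)+C_n\Omega(\bar u,t).$$
By this and (3.3), the term $\omega_{\mathcal F}$ can be dropped from Proposition 3.1, both for $\bar u$ and for $u^c$.

We have $\Omega(\bar u,t)\le C\Omega(u,t)$. The identity $gu^c-u^c=(gu-u)^c-(gu^N)^c$ gives
$$\Omega(u^c,t)\le C\Omega(u,t)+C\omega(\bar u,t).$$
Apply Proposition 3.1 with exponent $\gamma/2$, first to $\bar u$ and then to $u^c$. ∎

## 4. A Hölder leaf conjugacy

Write $|x-y|$ for the distance in $X$ and $\mathrm{Exp}$ for the exponential map of $X$. For nearby $x,y$, let $\pi_x(y)$ be the point nearest to $y$ in the plaque of $x$. It depends smoothly on $(x,y)$.

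Put $d^\perp(x,y)=|y-\pi_x(y)|$. In a foliation chart, $d^\perp(x,y)$ is comparable to the distance between the transverse coordinates of $x$ and $y$. In particular, it changes by at most a fixed factor when $x$ and $y$ move in their plaques.

**Lemma 4.1.** *There is $\tau_0>0$ such that for all $\tau,L>0$ there are a finite set $F\subset G'$ and $\delta>0$ with the following property. Suppose that $d_1$ is small, $|x-y|\le\delta$ and $d^\perp(x,y)\ge\tau|x-y|$. Then for some $g\in F$, the points $x'=\rho'(g)x$ and $y'=\rho'(g)y$ satisfy*
$$d^\perp(x',y')\ge\max\big(L|x-y|,\ \tau_0|x'-y'|\big).$$

*Proof.* Choose $\tau_0$ so that $|w^N|\ge3\tau_0|w|$ on each $E^u_a$, $a\in A$. Let $w$ be a unit vector with $|w^N|\ge\tau/2$. By (2.2) there is $a\in A$ for which $a^nw$ grows exponentially and its direction approaches $E_a^u$. So some $g=a^n$ satisfies
$$|(gw)^N|>2\max(L,\tau_0|gw|).$$
By compactness, finitely many $g$ serve for all such $w$. Apply this to the direction of $\mathrm{Exp}_x^{-1}y$. The errors made by replacing $\rho'(g)$ with $D\rho(g)$ are $(O(\delta)+o(1))|x-y|$. ∎

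**Lemma 4.2.** *Relation (2.1) holds for $g$ in any fixed compact subset of $G$.*

*Proof.* Only lattices need an argument. Fix $k\in G$. Since $G'$ is normal, $\theta_1=\rho(k)^{-1}\theta\rho'(k)$ also satisfies (II). Let $f(x)=d^\perp(\theta x,\theta_1x)$.

Apply Lemma 4.1 for the action $\rho$, with $\tau=1$ and $L$ large, to the points $\pi_{\theta x}(\theta_1x)$ and $\theta_1x$. By (2.1) for $\theta$ and $\theta_1$, each $x$ has some $g\in G'$ with $f(\rho'(g)x)\ge2f(x)$. As $f$ is bounded, $f=0$. This is (2.1) for $k$. ∎

**Lemma 4.3.** *There is $\beta\in(0,\frac12]$ such that for every $\tau>0$, if $d_1$ and $|x-y|$ are small in terms of $\tau$, then*
$$d^\perp(x,y)\le\tau|x-y|+C_\tau\,d^\perp(\theta x,\theta y)^{2\beta}.$$

*Proof.* Suppose $d^\perp(x,y)>\tau|x-y|$. Apply Lemma 4.1 once with parameters $(\tau,2)$, and then repeatedly with parameters $(\tau_0,2)$. Stop when the distance first exceeds the radius $\delta_*$ belonging to $(\tau_0,2)$, which we may take small.

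The distance at least doubles at each step, so the number of steps is $n\le C+\log_2(1/|x-y|)$. The final pair $x_n,y_n$ is at distance at most $C\delta_*$ and satisfies $d^\perp(x_n,y_n)\ge\tau_0\delta_*$. Since $\theta$ is close to the identity, $d^\perp(\theta x_n,\theta y_n)\ge c$.

By (2.1), each step after the first multiplies the transverse distance of the $\theta$-images by at most a constant $C_*\ge2$ that is independent of $\tau$. The first step multiplies it by at most $C_\tau$. Hence
$$d^\perp(\theta x,\theta y)\ge c_\tau|x-y|^{\log_2C_*}.$$
Take $2\beta=1/\log_2C_*$. ∎

Call a map $X\to X$ *small* if, in charts, its difference from the identity has $C^\beta$ norm $o(1)$ and has Lipschitz constant $o(1)$ along plaques.

**Proposition 4.4.** *There is a small homeomorphism $\psi(x)=\mathrm{Exp}_x\zeta(x)$, with $\zeta$ a section of $N$, such that the action $\rho''=\psi^{-1}\rho'\psi$ has the following property. For $g$ in any fixed compact set, the map $\chi_g=\rho''(g)\rho(g)^{-1}$ is small, and $\chi_g(x)\sim x$ for all $x$.*

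*Proof.* Consider the map that sends $w\in N_x$ to the transverse coordinate of $\theta(\mathrm{Exp}_xw)$. It is uniformly $o(1)$-close to a local diffeomorphism that sends $0$ to the transverse coordinate of $x$. By Brouwer's theorem we can choose $\zeta(x)\in N_x$ of size $o(1)$ such that $\psi(x)=\mathrm{Exp}_x\zeta(x)$ satisfies $\theta\psi(x)\sim x$.

For nearby $x,x'$, smoothness of $\mathrm{Exp}$ gives, in a local trivialization,
$$|\zeta(x)-\zeta(x')|\le C\big(d^\perp(\psi x,\psi x')+d^\perp(x,x')+\|\zeta\|_\infty|x-x'|\big),$$
$$|\psi x-\psi x'|\le C\big(|x-x'|+|\zeta(x)-\zeta(x')|\big).$$
Also $d^\perp(\theta\psi x,\theta\psi x')\le Cd^\perp(x,x')$. Apply Lemma 4.3 to $\psi x,\psi x'$ with $\tau$ small, and absorb the term $C\tau|\zeta(x)-\zeta(x')|$. We get
$$|\zeta(x)-\zeta(x')|\le C(\tau+o(1))|x-x'|+C_\tau d^\perp(x,x')^{2\beta}.$$
With $\tau$ fixed, this bounds $\zeta$ in $C^{2\beta}$. By interpolation, $\|\zeta\|_{C^\beta}=o(1)$. Since $\tau$ is arbitrary, the Lipschitz constant of $\zeta$ along plaques is $o(1)$. Thus $\psi$ is small.

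If $\psi(x)=y$, then $x=\pi_{\theta y}(y)$, so $\psi$ is injective. By invariance of domain it is a homeomorphism. By Lemma 4.2, $\theta(\rho'(g)\psi(g^{-1}x))\sim x$. Therefore
$$\chi_g(x)=\pi_x\big(\rho'(g)\psi(g^{-1}x)\big).$$
The map $\rho(g)\psi\rho(g)^{-1}$ is small. It stays small after composition on the left with $\rho'(g)\rho(g)^{-1}$, which is $o(1)$-close to the identity in $C^1$. Since $\pi$ is smooth and $\pi_x(x)=x$, the map $\chi_g$ is small. ∎

## 5. Solving the equation along the leaves

Let $\exp$ be the leafwise exponential map. For a section $v$ of $T\mathcal F$, let $\exp v$ be the map $x\mapsto\exp_xv(x)$. Define $T_gv$ by
$$\exp(T_gv)=\rho''(g)\circ\exp v\circ\rho(g)^{-1}.$$
Since $\rho$ is leafwise isometric, the right side equals $\chi_g\circ\exp(gv)$. Thus
$$T_gv=gv+r_g(gv),\qquad r_g(x,w)=\exp_x^{-1}\chi_g(\exp_xw)-w.$$
There is a fixed $\delta_0>0$ such that, for $\|v\|_\infty\le\delta_0$ and $g,k$ in any fixed compact set, these expressions are defined and $T_{gk}v=T_gT_kv$. By Proposition 4.4, in local trivializations,
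$$|r_g|=o(1),\qquad|r_g(x,w)-r_g(x',w')|\le o(1)\big(|w-w'|+|x-x'|^\beta\big).\tag{5.1}$$
When $x\sim x'$, the exponent $\beta$ can be replaced by $1$.

In this section $m=1$ and $p=4d/\beta$. Put $\|v\|_{\mathcal B}=\sup_tt^{-\beta}\omega(v,t)$. The resulting space $\mathcal B$ embeds compactly in $C^{\beta/2}$, and $P$ is bounded on it by Lemma 3.3. By (a) and (5.1),
$$\|r_g(v)\|_{\mathcal B}\le o(1)(1+\|v\|_{\mathcal B}).\tag{5.2}$$

Fix a probability measure $\mu$ supported in $S$ with a continuous density with respect to Haar measure.

**Lemma 5.1.** *There are $C_0,c>0$ such that for each $n$ there is an integer $L>n$ with the following property. Let $g\mapsto c_g$ be a continuous map $S^{2L}\to L^p(T\mathcal F)$, and let $\eta>0$. Suppose that*
$$\|c_g\|_0\le\eta\quad(g\in S),\qquad\|c_{gk}-c_g-gc_k\|_0\le\eta/L\quad(g,k\in S^L).$$
*Then $b=\int c_g\,d(\nu_n*\mu)(g)$ satisfies $\|c_g+gb-b\|_0\le C_0e^{-cn}\eta$ for all $g\in S$.*

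*Proof.* Normalize $\eta=1$ and fix $n$. Consider any sequence $c^L$ satisfying the hypotheses, with $L\to\infty$. By induction, $\|c_g^L\|_0\le2|g|$ on $S^L$.

The functions $F^L(g)=\int c^L_{gk}\,d\mu(k)$ are bounded and equicontinuous on compact sets, because $g\mapsto g\mu$ is continuous in total variation. On compact sets they satisfy
$$F^L(gk)=c_g^L+gF^L(k)+O(1/L).\tag{5.3}$$
Hence the ultralimit $z(g)$ of $F^L(g)-F^L(e)$ is a continuous cocycle for the isometric action on the ultrapower of $L^p(T\mathcal F)$, and $\|z(g)\|\le3|g|$.

This ultrapower is isometric to a subspace of an $L^p$ space. Since $gz(k)=z(gk)-z(g)$, the closed span $Y$ of $z(G)$ is invariant, and $G$ acts strongly continuously on it. Apply (III) to the representation
$$(y,t)\mapsto(gy+tz(g),t)$$
on $Y\oplus_p\mathbb R$, whose norm is at most $1+3|g|$. It shows that $\int z\,d\nu_n$ is within $Ce^{-cn}$ of a fixed point of the affine isometric action. Here $C$ and $c$ depend only on $G$, $S$ and $p$. So for all $g$,
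$$\Big\|\int\big(z(gk)-z(k)\big)\,d\nu_n(k)\Big\|\le2Ce^{-cn}.$$

By (5.3),
$$c^L_g+gb^L-b^L=\int\big(F^L(gk)-F^L(k)\big)\,d\nu_n(k)+O(1/L).$$
By equicontinuity, the supremum over $g\in S$ of the norm of this expression has ultralimit at most $2Ce^{-cn}$. So for $C_0=3C$ there is no sequence of counterexamples. ∎

**Proposition 5.2.** *There is a unique continuous section $v$ of $T\mathcal F$ with $\|v\|_\infty\le\delta_0$, $Pv=0$ and $T_gv=v$ for all $g\in S$. It satisfies $\|v\|_{\mathcal B}=o(1)$.*

*Proof.* If $v$ and $v'$ are two solutions, then (3.3) and (5.1) give $\|v-v'\|_0\le o(1)\|v-v'\|_0$. This proves uniqueness.

Fix $\kappa>0$ with $36\kappa<1$ and $5\kappa\|1-P\|_{\mathcal B}\le1$. We will choose a large $n$ depending only on $\kappa$ and $\rho$. Next, $\delta>0$ is any number small enough that the sections below are bounded by $\delta_0$. Finally, $d_1$ is small in terms of $n$ and $\delta$. It suffices to find a solution in
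$$\mathcal C=\{v:\|v\|_{\mathcal B}\le\delta,\ Pv=0\}.$$

The set $\mathcal C$ is compact in $C^0$. Let $v\in\mathcal C$ minimize
$$\operatorname{disp}(v)=\sup_{g\in S}\|T_gv-v\|_0,$$
and let $\eta$ be the minimum. Then $\eta\le\operatorname{disp}(0)\le\delta$. Suppose that $\eta>0$.

*Step 1: averaging reduces the displacement.* Put $c_g=T_gv-v$. Then
$$c_{gk}-c_g-gc_k=r_g(gT_kv)-r_g(gv),$$
which has norm at most $o(1)\|c_k\|_0$. By induction $\|c_k\|_0\le2L\eta$ on $S^L$, so Lemma 5.1 applies. Put
$$w=v+(1-P)b=(1-P)\int T_gv\,d(\nu_n*\mu)(g).$$
Then $Pw=0$ and
$$T_gw-w=c_g+gb-b+r_g(gw)-r_g(gv).$$
Using (5.1) and (5.2), we obtain
$$\operatorname{disp}(w)\le2C_0e^{-cn}\eta,\qquad\|w\|_{\mathcal B}\le e^{C_1n}\delta,$$
where $C_1$ is independent of $n$ and $\delta$.

*Step 2: the linear estimate.* Since $gw-w=(T_gw-w)-r_g(gw)$, we have $\Omega(w,t)\le\operatorname{disp}(w)+o(1)t^\beta$. Proposition 3.5 gives
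$$\omega(w,t)\le C_\gamma\tau^{-\gamma}\big[e^{C_1n}\delta\tau^\beta t^\beta+2C_0e^{-cn}\eta+o(1)t^\beta\big].$$
Take
$$C_2=2(C_1+1)/\beta,\qquad\gamma=\min\big(\beta/2,\ c/(2C_2)\big),\qquad\tau=e^{-C_2n}.$$
Then $\tau^{\beta-\gamma}e^{C_1n}\le e^{-n}$ and $\tau^{-\gamma}e^{-cn}\le e^{-cn/2}$, and $\gamma$ does not depend on $n$. So for $n$ large and $d_1$ small,
$$\operatorname{disp}(w)\le\eta/2,\qquad\omega(w,t)\le\kappa(\delta t^\beta+\eta)\quad(0<t\le1).$$

*Step 3: smoothing returns to $\mathcal C$.* Define $t_0\le1$ by $\delta t_0^\beta=\eta$. Choose $w'$ with $\|w-w'\|_0+t_0\|w'\|_1\le3\kappa\eta$. Then
$$\omega(w',t)\le t\|w'\|_1\le3\kappa\delta t^\beta\quad(t\le t_0),$$
$$\omega(w',t)\le\omega(w,t)+3\kappa\eta\le5\kappa\delta t^\beta\quad(t\ge t_0).$$
Hence $v'=(1-P)w'$ lies in $\mathcal C$, and $\|v'-w\|_0\le6\kappa\eta$. Therefore
$$\operatorname{disp}(v')\le\operatorname{disp}(w)+3\|v'-w\|_0\le\eta/2+18\kappa\eta<\eta.$$
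This contradicts minimality, so $\eta=0$. ∎

Define
$$\phi=\exp v,\qquad h=h_{\rho'}=\psi\circ\phi.$$
Then $h\rho(g)=\rho'(g)h$ for $g\in S$, and hence for all $g\in G$. It remains to prove that $h$ is regular and invertible.

## 6. Regularity

For small $w\in T_xX$, let $y=\exp_xw^c$. Let $w'\in N_y$ be the parallel transport of $w^N$ along the leaf geodesic from $x$ to $y$, for a fixed connection on $N$. Put $e_x(w)=\mathrm{Exp}_yw'$. The map $e$ is smooth, $e_x(0)=x$, and $De_x(0)=I$.

By construction, $h(x)=e_x(u(x))$ for a vector field $u$ with $u^c=v$. Thus $Pu^c=0$ and $\|u\|_\infty=o(1)$. Also $u\in C^{s_0}$ with $s_0=\beta^2/2$.

The conjugacy equation becomes
$$u-gu=R_g(\cdot,gu),\qquad R_g(x,w)=e_x^{-1}\rho'(g)e_{g^{-1}x}(g^{-1}w)-w\qquad(g\in S).\tag{6.1}$$
On a fixed disc bundle write $R_g=R_g^0+R_g^1$, where $R_g^0$ is the value of $R_g$ for $\rho'=\rho$. The map $R^0_g$ is smooth and vanishes to second order at $w=0$. The $C^r$ norm of $R_g^1$ is bounded in terms of $d_r$, and is $O(d_r)$ when $d_r\leq1$. In particular, in charts,
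$$|\partial_wR_g|\le C(d_1+|w|),\qquad|R_g|+|\partial_xR_g|\le C(d_1+|w|^2).\tag{6.2}$$

**Lemma 6.1.** *Given $m$ and $p$, there are $\epsilon_0,C>0$ with the following property. If $s\ge s_0$ and $\Omega(u,t)\le\epsilon_0\omega(u,t)+Kt^s$ on $(0,1]$, then $\omega(u,t)\le CKt^s$.*

*Proof.* In Proposition 3.5 take $\gamma=s_0/2$. Choose $\tau<1$ with $C_\gamma\tau^{s_0/2}\le\frac14$, and then $\epsilon_0$ with $C_\gamma\tau^{-\gamma}\epsilon_0\le\frac12$. Absorb the term containing $\epsilon_0$. Since $\omega(u,t)=O(t^{s_0})$, Lemma 3.2 applies. ∎

### The estimate in Theorem A(1)

Take $m=1$ and $p>d$. By (a), (6.1) and (6.2),
$$\Omega(u,t)\le o(1)\,\omega(u,t)+C(d_1+\|u\|_\infty^2)\,t.$$
Lemma 6.1 shows that $u\in W^{1,p}$ and $\|u\|_1\le C(d_1+\|u\|_\infty^2)$. By Sobolev embedding, $\|u\|^2_\infty\le o(1)\|u\|_1$. Hence $\|u\|_1\le Cd_1$, which gives $\|h-\mathrm{id}\|_{W^{1,p}}\le C_pd_1$.

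### The estimate in Theorem A(2)

Let $\rho'$ be $C^r$ with $r>1$, and fix an integer $m>r$. We use a finite difference form of Bony's paralinearization. Let $F\in C^r$ and $U\in C^q$, where $0<q<r$ and $q$ is not an integer. Then
$$\Delta_y^m(F\circ U)(x)=DF(U(x))\,\Delta_y^mU(x)+O(|y|^{q^+}),\tag{6.3}$$
where
$$q^+=q\min(r,2)\ \text{ if }q<1,\qquad q^+=\min(r,q+1)\ \text{ if }q>1.$$
The implied constant depends only on the exponents and the norms of $F$ and $U$.

To prove (6.3), put $Z_j=U(x+jy)-U(x)$ for $0\le j\le m$. If $q<1$, expand $F$ to first order at $U(x)$. The remainder is $O(|Z_j|^{\min(r,2)})$, as required.

If $q>1$, use the Taylor polynomial of $F$ of degree $\lfloor r\rfloor$. The remainder is $O(|y|^r)$. Let $\mathcal N$ be the part of this polynomial of degree at least two. We have $Z_j=Y(jy)+O(|y|^q)$ for a polynomial $Y$ with $Y(0)=0$. So
$$\mathcal N(Z_j)=\mathcal N(Y(jy))+O(|y|^{q+1}).$$
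The $m$-th difference of the polynomial $\mathcal N\circ Y$ is $O(|y|^m)$. This proves (6.3).

Now suppose $u\in C^q$ with $q\geq s_0$. Apply (6.3) with $F=R_g$ and $U(x)=(x,(gu)(x))$. Since $m\geq2$, we have $\Delta^m_yx=0$. So (6.1), (6.2) and (a) give
$$\Omega(u,t)\le o(1)\,\omega(u,t)+Kt^{q^+}.$$
Here $K$ depends on bounds for $d_r$ and $\|u\|_{C^q}$, but the factor $o(1)$ depends only on $d_1$. By Lemma 6.1, $u$ is bounded in $B^{q^+}_{p,\infty}$, and hence in $C^{q'}$ for every $q'<q^+-d/p$.

Given $s<r$, fix $p>2d$ so large that
$$(1-d/p)\min(r,2)-d/p>1,\qquad r-d/p>s.$$
The $W^{1,p}$ estimate lets us start with $q=1-d/p$. One step brings the exponent above $1$. Each later step either raises it by at least $\frac12$ or brings it above $s$. After finitely many steps we obtain the required $C^s$ bound. The smallness required of $d_1$ depends only on $m$ and $p$.

## 7. Invertibility

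The map $\phi$ lies in $W^{1,p}$ with $p>d$, so it is differentiable almost everywhere. It moves each point within its plaque. Let $j$ be its signed leafwise Jacobian.

**Lemma 7.1.** *For each $q<\infty$, if $d_1$ is small, then $j>0$ almost everywhere and $1/j\in L^q$.*

*Proof.* For $g\in S$ we have $\phi=\chi_g\circ(\rho(g)\phi\rho(g)^{-1})$. The map $\chi_g-\mathrm{id}$ has leafwise Lipschitz constant $o(1)$. So wherever both leafwise derivatives exist, that of $\phi$ is obtained from that of $\rho(g)\phi\rho(g)^{-1}$ by multiplying on the left by a matrix $I+o(1)$. Since $\rho$ is leafwise isometric,
$$j(x)=(1+o(1))\,j(g^{-1}x)\quad\text{almost everywhere}.\tag{7.1}$$

Put $W=\nabla_{\mathcal F}v$. The equation $v=gv+r_g(gv)$ and the leafwise form of (5.1) give
$$|W-gW|\le o(1)(1+|gW|).$$
Let $Y$ be any invariant measurable set. Then $P(1_YW)=1_Y\nabla_{\mathcal F}Pv=0$. So (3.3) with $p=2$ gives, after absorption,
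$$\|1_YW\|_{L^2}\le o(1)\operatorname{vol}(Y)^{1/2},$$
uniformly in $Y$.

Let $E=\{j\ge\frac12\}$. This set contains all points at which $|v|$ and $|W|$ are below a fixed constant. By Chebyshev's inequality, $E$ contains at least half of every invariant set. Applying this to $Y=\{P1_E<\frac12\}$ shows that $P1_E\ge\frac12$ almost everywhere.

By (7.1) there is a positive $\epsilon=o(1)$ such that $Y_n=\{j<\frac12e^{-\epsilon n}\}$ is essentially disjoint from $gE$ for every $g\in S^n$. By (III),
$$0=\langle\nu_n1_E,1_{Y_n}\rangle\ge\tfrac12\operatorname{vol}(Y_n)-Ce^{-cn}\operatorname{vol}(Y_n)^{1/2}.$$
Hence $\operatorname{vol}(Y_n)\le Ce^{-2cn}$. The lemma follows once $q\epsilon<2c$. ∎

### Proof that $h$ is a homeomorphism

By invariance of domain, it suffices to show that $\phi$ is injective. We follow [B].

Take concentric balls $U'\Subset U$ of fixed size in a foliation chart. There $\phi$ preserves the transverse coordinate, so $\det D\phi$ is comparable to $j$. For $d_1$ small we have
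$$\phi\in W^{1,2d^2},\qquad\det D\phi>0\ \text{almost everywhere},\qquad 1/\det D\phi\in L^{2d}.$$
Since $\phi$ is uniformly close to the identity, $\phi|_U$ has degree one over $U'$. By the degree and area formulas for Sobolev maps [FG], almost every $y\in U'$ has exactly one preimage $k(y)\in U$.

For $\xi\in C_c^\infty(U',\mathbb R^d)$, change of variables and the Piola identity give
$$\int_{U'}k^i\operatorname{div}\xi=\int_Ux^i\,\big((\operatorname{div}\xi)\circ\phi\big)\det D\phi=-\int_U\big(\operatorname{adj}D\phi\cdot\xi\circ\phi\big)^i.$$
Thus $k$ has weak derivative $(D\phi)^{-1}\circ k$. By the Cauchy–Schwarz inequality,
$$\int_{U'}|Dk|^{d+1}\le C\int_U|D\phi|^{d^2-1}(\det D\phi)^{-d}<\infty.$$
So $k$ has a continuous representative.

Because $\det D\phi>0$ almost everywhere, preimages of null sets are null. Hence $k\circ\phi=\mathrm{id}$ almost everywhere on the open set $U\cap\phi^{-1}(U')$, and therefore everywhere on it.

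Cover $X$ by finitely many such balls $U'$. Two points with the same image both lie in one of the sets $U\cap\phi^{-1}(U')$, so they coincide. This completes the proof of Theorem A(1). ∎

### Proof that $h$ is a diffeomorphism in Theorem A(2)

By §6 we may assume $u\in C^{1+\alpha}$ for some $\alpha\in(0,1)$ depending only on $r$. Then $j$ is $\alpha$-Hölder. Lemma 7.1 with $q=d/\alpha$ shows that $j$ has no zero. On the plaque of $x$ we have $\phi=\pi_x\circ h$. So $Dh$ is injective on $T\mathcal F$.

Suppose $D_xh(w)=0$ with $w\notin T\mathcal F$. By (2.2), choose $a\in A$ with $w\notin E^{cs}_a$. The splitting (2.2) is dominated, so $\rho'(a)$ has an invariant splitting $E'^{cs}\oplus E'^u$ that is $o(1)$-close to it. For both maps there are common rates $1<\lambda_1<\lambda_2$ such that the $n$-th iterate expands the first summand by at most $C\lambda_1^n$ and the second by at least $c\lambda_2^n$.

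The map $Dh$ is bounded and intertwines the two derivatives. Comparing forward and backward growth shows that it respects the splittings. So $D_xh$ kills the nonzero $E_a^u$-component of $w$. The function
$$j^u(y)=\big|\det\big(D_yh:E^u_a\to E'^u\big)\big|$$
therefore vanishes at $x$.

By the chain rule, $j^u(ay)=(1+o(1))j^u(y)$. In particular, $j^u(a^{-n}x)=0$ for all $n$. The strong unstable manifolds of $\rho(a)$ are uniformly smooth [HPS], so $j^u$ is uniformly $\alpha$-Hölder along them. For $y$ in the local unstable manifold of $x$ we get
$$j^u(y)\le(1+o(1))^nj^u(a^{-n}y)\le K(1+o(1))^n\lambda_2^{-n\alpha},$$
with $K$ independent of $n$. The right side tends to $0$ as $n\to\infty$.

So the restriction of $h$ to this manifold nowhere has full rank. By the constant rank theorem, applied where the rank is largest, it is not injective. This is a contradiction. Hence $Dh$ is everywhere invertible, and Theorem A(2) is proved. ∎

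## 8. Proof of Theorem A(3)

Put $\varepsilon(\alpha)=\varepsilon(1+\alpha,1+\alpha/2)$. Choose an increasing sequence $q_i\to r$ with $q_0=1$ and $q_1=1+\alpha/2$. By Theorem A(2), $h_0=h_{\rho'}$ is a $C^{q_1}$ diffeomorphism conjugating $\rho$ to $\rho'$.

We claim that any conjugating $C^{q_{i+1}}$ diffeomorphism $h_i$ can be approximated in $C^{q_i}$ by conjugating $C^{q_{i+2}}$ diffeomorphisms.

Mollify $h_i$ to get smooth diffeomorphisms $f_k$ that converge to $h_i$ in $C^1$ and are bounded, together with their inverses, in $C^{q_{i+1}}$. The actions $\rho_k=f_k^{-1}\rho'f_k$ are $C^r$. They satisfy $d_1(\rho_k)\to0$, and $d_{q_{i+1}}(\rho_k)$ is bounded.

Fix $q\in(q_i,q_{i+1})$, and apply Theorem A(2) to $\rho_k$ twice, for large $k$.

- With exponents $(q_{i+3},q_{i+2})$, it shows that $h_{\rho_k}$ is a $C^{q_{i+2}}$ diffeomorphism.
- With exponents $(q_{i+1},q)$, it shows that the same maps $h_{\rho_k}$ are bounded in $C^q$.

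By Theorem A(1), $h_{\rho_k}\to\mathrm{id}$ uniformly. The maps $f_k\circ h_{\rho_k}$ conjugate $\rho$ to $\rho'$, are bounded in $C^q$, and converge uniformly to $h_i$. By interpolation they converge in $C^{q_i}$. This proves the claim.

Given $\eta>0$, use the claim to choose $h_{i+1}$ inductively with $\|h_{i+1}-h_i\|_{C^{q_i}}<2^{-i}\eta$. For every $s<r$, a tail of this sequence converges in $C^s$. The limit intertwines $\rho$ and $\rho'$ and is within $2\eta$ of $h_0$ in $C^1$. For small $\eta$ it is therefore a diffeomorphism. ∎

## 9. Proof of Theorem B

### Part 1

The construction uses the absence of a spectral gap in supremum norms; compare [Pe].

Let $\rho$ be isometric, let $S$ be a finite symmetric generating set, and let $x_0$ have an infinite orbit $O$. Let $\operatorname{dist}_O$ be the distance in the Schreier graph of $O$. Put
$$b_n(x)=\tfrac1n\max\big(n^2-\operatorname{dist}_O(x,x_0),\,0\big)\qquad(x\in O).$$
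This function has finite support, equals $n$ at $x_0$, and changes by at most $1/n$ under a generator.

Let $f^t$ be the flow on $\mathbb R^d$ of the vector field $V(w)=\xi(|w|)w$, where $\xi$ is smooth, equals $1$ near $0$, and is supported in $[0,1)$. Let $f^t_{x,\epsilon}$ be the map $w\mapsto\epsilon f^t(w/\epsilon)$ in normal coordinates at $x$, extended by the identity. Since $f^t$ commutes with orthogonal maps,
$$\rho(g)f^t_{x,\epsilon}\rho(g)^{-1}=f^t_{gx,\epsilon}.$$

We have $f^t=\mathrm{id}+tV+O(t^2)$ in every $C^k$. So for small $|t|$ and $\epsilon$, the $C^r$ distance from $f^t_{x,\epsilon}$ to the identity is comparable to $|t|\epsilon^{1-r}$. Define
$$F_n=\prod_{x\in O}f_{x,\epsilon}^{\,\epsilon^{r-1}b_n(x)},\qquad\rho_n=F_n\rho F_n^{-1}.$$

Choose $g_n$ with $b_n(g_n^{-1}x_0)=0$, and take $\epsilon=\epsilon(n)$ small. For $g\in S\cup\{g_n\}$ we then have
$$\rho_n(g)\rho(g)^{-1}=\prod_{x\in O}f_{x,\epsilon}^{\,\epsilon^{r-1}(b_n(x)-b_n(g^{-1}x))},$$
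and the supports of the nontrivial factors are $\epsilon$-separated. Hence $d_r(\rho_n)=O(1/n)$.

On the other hand, $\|\rho_n(g_n)\|_{C^r}\to\infty$. For $r>1$ this follows from the estimate above, because we may take $n\epsilon^{r-1}$ small. For $r=1$, the factor at $x_0$ has derivative $e^nI$ at $x_0$.

Let $\mathcal X$ be the closure of the set of smooth conjugates of $\rho$ in the space of $C^r$ actions. It is a complete metric space. For each $K$, the set
$$\{\rho'\in\mathcal X:\ \sup_g\|\rho'(g)\|_{C^r}>K\}$$
is open, by lower semicontinuity of the norm. It is also dense: conjugating the sequence $\rho_n$ by a fixed smooth diffeomorphism approximates the corresponding conjugate of $\rho$.

By Baire's theorem there are actions arbitrarily $C^r$-close to $\rho$ whose image is unbounded in $C^r$. A $C^r$ conjugate of an isometric action has bounded image. ∎

### Part 2

Here $TX=Q$. Lemma 4.1, applied to $\rho$, shows that a homeomorphism near the identity that commutes with $\rho$ is the identity. So the conjugacy of Theorem A(3) equals $h_{\rho'}$, and $u\in C^s$ for all $s<r$. Put $k=\lfloor r\rfloor$. By Theorem A and interpolation, $\|u\|_{C^k}\to0$ as $d_r\to0$.

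Fix an integer $m>r$ and an interval $I=[s_1,r]$ with $k<s_1<r$. We use (3.1) in Hölder spaces, on which pseudodifferential operators have the usual mapping properties [T].

In (3.2), $a^n\ell$ is now a bounded constant functional, and $a^nV$ is right-invariant of size at most $C\lambda^n$. For $0<\gamma<1$, composition with $\rho(a^n)$ has norm at most $Ce^{C_3\gamma n}$ on $C^\gamma$, with $C_3$ independent of $\gamma$. Thus
$$\|\mathcal K_n\|_{C^\gamma\to C^\gamma}\le C_\gamma e^{C_3\gamma n},\qquad\|\mathcal K_n\|_{C^{m+\gamma}\to C^{m+\gamma}}\le C_\gamma e^{C_3\gamma n}\lambda^{mn}.$$
By interpolation, the norm of $\mathcal K_n$ on $C^s$ is at most $C_\gamma e^{C_3\gamma n}\lambda^{(s-\gamma)n}$, uniformly for $s\in I$. Choose $\gamma$ small and then $n$ large, so that this is at most $\frac12$. Since $\Pi_0=\mathcal L^{-1}$ here, (3.1) gives
$$\|u\|_{C^s}\le C\big(\|u\|_{C^k}+\sup_{g\in S}\|gu-u\|_{C^s}\big).$$

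By (6.1), the decomposition $R_g=R_g^0+R_g^1$ and the chain rule,
$$\|gu-u\|_{C^s}\le C\big(d_r+\|u\|_{C^k}\big)\big(1+\|u\|_{C^s}\big).$$
Both constants are uniform for $s\in I$. For $d_r$ small we can absorb the finite quantity $\|u\|_{C^s}$, which gives
$$\|u\|_{C^s}\le C\big(d_r+\|u\|_{C^k}\big)\qquad(s_1\le s<r).$$
Letting $s\uparrow r$ shows that $u\in C^r$, and that $\|u\|_{C^r}\to0$ as $d_r\to0$. ∎
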